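\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\eps}{\varepsilon}
\newcommand{\Oh}{\mathcal{O}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cost}{\operatorname{cost}}
\newcommand{\opt}{\mathrm{opt}}
\newcommand{\IDS}{\textsc{Independent Dominating Set}}

\title{Approximation and Excluded Minors:\\ a scheme for \IDS}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that \IDS, the problem of finding a smallest maximal independent set,
has a randomized polynomial-time approximation scheme on planar graphs and, more
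generally, on $K_{3,t}$-minor-free graphs for every fixed $t$. No bound on the
degrees is assumed. To the best of our knowledge, not even a constant-factor
approximation was known for planar graphs. The algorithm reduces the problem to a
weighted 2-CNF formula with a small number of local domination constraints, and
rounds a constant level of the Sherali--Adams hierarchy for this formula.

The restriction on the excluded minor is needed: on graphs with no $K_5$ minor and
no $K_{4,4}$ minor, approximation within $n^{1-\eps}$ is NP-hard. Thus, for
$K_{s,t}$-minor-free graphs with $s\le t$, the border of approximability lies
between $s=3$ and $s=4$.
\end{abstract}

\section{Introduction}

\paragraph*{Independent domination and approximation.}
A set of vertices is independent and dominating exactly when it is a maximal
independent set. In \IDS\ we look for a smallest such set in a graph $G$; its size
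is denoted by $i(G)$. This is one of the least approximable of the classic graph
problems. Irving~\cite{Irving} ruled out constant factors, and
Halld\'orsson~\cite{Hall} ruled out the factor $n^{1-\eps}$, unless
$\mathrm{P}=\mathrm{NP}$. The problem is APX-hard in bounded degree~\cite{CC} and
NP-hard on cubic planar graphs~\cite{Manlove}.

Apart from the classes where the problem is solvable exactly, the positive results
that we know of limit the number of independent neighbors of a vertex. Examples are
the $5$-approximation for unit disk graphs of Marathe et al.~\cite{Marathe}, the
approximation scheme of Hurink and Nieberg~\cite{HN} for graphs of polynomially
bounded growth, and the approximate Turing kernel of Kratsch and Kunz~\cite{KK},
which is parameterized by treewidth and maximum degree. Under such a limit, a
conflict between two partial solutions can be repaired at bounded cost.

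\paragraph*{Sparsity.}
On planar graphs, both \textsc{Independent Set} and \textsc{Dominating Set} have
approximation schemes by the technique of Baker~\cite{Baker}. There are now general
frameworks for such results, based on monotone first-order
formulas~\cite{DGKS,DvBaker,DvMeta}, bidimensionality~\cite{DH}, local
search~\cite{HPQ}, and valued constraint satisfaction~\cite{MWZ}.

\IDS\ falls outside these frameworks. Its solutions are closed neither under subsets
nor under supersets, and $i(G)$ is not bounded by any function of the domination
number, even in trees. More importantly, a choice at one vertex can have effects
arbitrarily far away. An edge $uv$ imposes the clause $\neg x_u\vee\neg x_v$, while
$w$ vertices with neighborhood $\{u,v\}$ impose the clause $x_u\vee x_v$ with
weight $w$. Such clauses form long chains of implications, which cannot be cut
cheaply at the boundary of a layer. As far as we know, the approximability of the
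problem on planar graphs of unbounded degree has remained open.

\paragraph*{Approximation results.}
We show that the problem has an approximation scheme on these graphs.

\begin{theorem}\label{thm:main}
For every integer $t\ge3$ and every $\eps>0$ there is a randomized algorithm that,
given a $K_{3,t}$-minor-free graph $G$, runs in expected polynomial time and returns
an independent dominating set of $G$. With probability at least $1/2$, this set has
size at most $(1+\eps)\,i(G)$.
\end{theorem}

The theorem covers planar graphs and graphs embeddable in any fixed surface. Its
proof goes through a statement about 2-CNF formulas, Theorem~\ref{thm:watched}, of
which the following is a special case. In \textsc{Min 2CNF Deletion} one minimizes
the weight of violated clauses, and the primal graph joins the variables that share
a clause. For arbitrary primal graphs, Agarwal et al.~\cite{ACMM} gave an
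$\Oh(\sqrt{\log n})$-approximation.

\begin{corollary}\label{cor:2cnf}
Weighted \textsc{Min 2CNF Deletion} has a randomized polynomial-time approximation
scheme on formulas whose primal graph excludes a fixed minor.
\end{corollary}

\paragraph*{Lower bounds.}
In contrast to Corollary~\ref{cor:2cnf}, Theorem~\ref{thm:main} does not extend to
all proper minor-closed classes. The classic reduction~\cite{Irving,Hall}, applied
to planar formulas, gives the following.

\begin{theorem}\label{thm:hard}
For every $\eps>0$, it is NP-hard to approximate $i(G)$ within $n^{1-\eps}$ on
$n$-vertex graphs that have neither a $K_5$ minor nor a $K_{4,4}$ minor.
\end{theorem}

So the two minors that characterize planarity behave in opposite ways. Excluding
$K_{3,3}$ yields an approximation scheme, and excluding $K_5$ leaves the problem
essentially as hard to approximate as it is in general.

\paragraph*{Our techniques.}
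The first part of the proof groups vertices by their neighborhoods in a small set,
as in the kernelization algorithms of Gajarsk\'y et al.~\cite{Gaj} and Drange et
al.~\cite{Drange}. After committing to some vertices, we find a set $Z$ of size
$\Oh_\eps(i(G))$ in which every other remaining vertex has at least two neighbors.
Only $\Oh(|Z|)$ vertices have three. The others form $\Oh(|Z|)$ classes, and a large
class behaves like a single weighted clause. We are left with a 2-CNF formula on
$\Oh_\eps(i(G))$ variables, together with domination constraints of bounded arity
and unit weight. The vertices to commit to are found by the round-or-cut
method~\cite{CFLP}.

The second part rounds a Sherali--Adams solution~\cite{SA} for this instance. The
solution defines edge lengths, closely related to the semimetric of~\cite{ACMM}. We
alternate three moves: conditioning on a few variables, as in~\cite{BRS}; fixing the
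variables that are nearly determined; and cutting along distance layers, as
in~\cite{KPR}. Fixed vertices are deleted, and the components are treated
separately. The central Lemma~\ref{lem:targets} says that boundedly many moves fix
almost all of any given weighted set of vertices, at almost no cost. Its proof
builds a minor out of deleted sets and measures progress by the distance to them.
In this it resembles the buffered decompositions of Abraham et al.~\cite{AGGNT} and
the Baker game~\cite{DvBaker}, but our metric changes with every conditioning. What
makes this affordable is a random threshold that costs $\Oh(\sigma)$ and advances by
about $\sigma\ln(1/\sigma)$ in expectation. Finally, we apply the lemma repeatedly to
the clauses that carry a maximum flow in the implication network~\cite{BH}, until a
minimum cut gives a nearly optimal assignment.

\paragraph*{Organization of the paper.}
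Section~\ref{sec:prelim} lists the external results that we use.
Section~\ref{sec:ids} derives Theorem~\ref{thm:main} from
Theorem~\ref{thm:watched}, which is proved in Section~\ref{sec:watched}.
Section~\ref{sec:hard} proves Theorem~\ref{thm:hard}, and
Section~\ref{sec:concl} collects open questions.

\section{Preliminaries}\label{sec:prelim}

\subsection{Notation}

Graphs are finite and simple. For a vertex set $U$, we write $N[U]$ for its closed
neighborhood, $N(U)=N[U]\setminus U$, and $\one_U$ for its indicator vector. We put
$(x)_+=\max(x,0)$. We often use the following observation: an independent set $I$
that leaves $q$ vertices undominated extends greedily to an independent dominating
set of size at most $|I|+q$.

\subsection{Neighborhoods and dominators}

In this subsection and in Section~\ref{sec:ids}, the constants in $\Oh(\cdot)$
depend only on $t$.

\begin{proposition}[\cite{Mader,Gaj}]\label{prop:sparse}
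A $K_{3,t}$-minor-free graph $G$ has $\Oh(|V(G)|)$ edges. For every nonempty
$X\subseteq V(G)$, the vertices outside $X$ have $\Oh(|X|)$ distinct neighborhoods
in $X$.
\end{proposition}

Let $X^+$ consist of $X$ and all vertices with at least three neighbors in $X$.

\begin{lemma}\label{lem:plus}
If $G$ is $K_{3,t}$-minor-free, then $G[X^+]$ has $\Oh(|X|)$ vertices and edges.
\end{lemma}
\begin{proof}
Fewer than $t$ vertices outside $X$ can share a neighborhood of size at least three
in $X$. Now apply Proposition~\ref{prop:sparse}.
\end{proof}

The next statement is Dvo\v{r}\'ak's approximation algorithm~\cite{DvDom}, in the
version for subsets proved by Drange et al.~\cite{Drange}.

\begin{proposition}\label{prop:dom}
Given a $K_{3,t}$-minor-free graph $G$ and $T\subseteq V(G)$, one can find in
polynomial time a set dominating $T$ whose size is within a factor $\Oh(1)$ of the
minimum.
\end{proposition}

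\subsection{Separators, partitions and oracles}

\begin{proposition}[\cite{AST,LT}]\label{prop:sep}
For fixed $t$ and $\eta>0$, one can find in polynomial time at most $\eta|V(G)|$
vertices of a $K_{3,t}$-minor-free graph $G$ whose removal leaves components of size
bounded in terms of $t$ and $\eta$.
\end{proposition}

\begin{proposition}[{\cite[Theorem 1]{AGGNT}}]\label{prop:padded}
For every $h$ there is $\gamma\in(0,1/4]$ with the following property. Given a
$K_{h,h}$-minor-free graph with nonnegative edge lengths, one can sample in
polynomial time a partition of its vertices such that any two vertices in one part
are at distance at most $1/4$, and each ball of radius $\gamma$ lies in one part
with probability at least $1/2$.
\end{proposition}

A separation oracle for $P\subseteq\mathbb{R}^n$ receives a rational point. It either
confirms that the point is in $P$, or returns a linear inequality that holds on $P$
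and fails at the point. We need only a special case of the ellipsoid method.

\begin{proposition}[{\cite[Theorem 6.4.1]{GLS}}]\label{prop:ellipsoid}
Suppose that $P$ is either empty or a single point of $\{0,1\}^n$. Given a separation
oracle for $P$, one can decide which case holds deterministically in
oracle-polynomial time.
\end{proposition}

\section{An approximation scheme for $K_{3,t}$-minor-free graphs}\label{sec:ids}

We first define the problem to which we reduce. A \emph{watched formula} consists of
a graph $H$, a Boolean variable $x_v$ for each vertex $v$, a set of clauses with
nonnegative weights, and a set $W\subseteq V(H)$ of \emph{watched} vertices. Each
clause has one variable, or two variables that are adjacent in $H$. We call $u$ a
\emph{rival} of $v$ if $\neg x_u\vee\neg x_v$ is a clause. For every $v\in W$ we
require that all two-variable clauses containing $\neg x_v$ are of this form. The
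\emph{degree} of the formula is the largest number of rivals of a watched vertex.

An assignment \emph{exposes} $v$ if $v$ and all its rivals have value $0$. The
\emph{cost} of the assignment is the weight of the violated clauses plus the number
of exposed watched vertices. The minimum cost is denoted by $\opt$.

\begin{theorem}\label{thm:watched}
Fix $h$, $\Delta$ and $\eps>0$. There is a randomized algorithm that, given a watched
formula of degree at most $\Delta$ on a $K_{h,h}$-minor-free graph, finds in expected
polynomial time an assignment of expected cost at most $(1+\eps)\opt+\eps|W|$.
\end{theorem}

Corollary~\ref{cor:2cnf} is the case $W=\emptyset$. The reduction consists of two
lemmas. Call $(U,Z)$ a \emph{frame} of $G$ if $U\subseteq Z\subseteq V(G)$, the set
$U$ is independent, and every vertex outside $Z\cup N[U]$ has at least two neighbors
in $Z$.

\begin{lemma}\label{lem:frame}
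For every $\eta>0$ there are a constant $\beta$ and a polynomial-time algorithm that,
given a $K_{3,t}$-minor-free graph $G$ and an integer $k$, outputs a list of frames.
If $k=i(G)$, then some listed frame satisfies $|Z|\le\beta k$ and
$|U|+i(G-N[U])\le(1+\eta)k$.
\end{lemma}

\begin{lemma}\label{lem:formula}
Fix $\eta\in(0,1/2]$. Let $(U,Z)$ be a frame of a $K_{3,t}$-minor-free graph $G$, and
let $G_0=G-N[U]$. In polynomial time one can construct a watched formula of degree at
most $\eta^{-2}$, on a minor of $G$ with $\Oh(|Z|/\eta)$ vertices, such that:
\begin{enumerate}[(a)]
\item $\opt\le(1+\Oh(\eta))\,i(G_0)$;
\item from any assignment $x$ one can compute in polynomial time an independent
dominating set of $G_0$ of size at most $\cost(x)+\Oh(\eta|Z|)$.
\end{enumerate}
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
For every $k\le|V(G)|$, apply Lemma~\ref{lem:frame} with accuracy $\eps/4$. For every
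listed frame, apply Lemma~\ref{lem:formula} with a small constant $\eta$, and then
Theorem~\ref{thm:watched} with $h=t$ and accuracy $\eta^2$. Adding $U$ to the
resulting solution for $G_0$ gives an independent dominating set of $G$. Return the
smallest set found.

For $k=i(G)$ and the frame promised by Lemma~\ref{lem:frame}, the expected size is at
most
\[
|U|+(1+\Oh(\eta))\,i(G_0)+\Oh(\eta\beta k).
\]
This is at most $(1+\eps/2)k$ when $\eta$ is small enough. The size is never below
$k$, so Markov's inequality applied to the excess finishes the proof.
\end{proof}

\subsection{Finding a frame}

This subsection proves Lemma~\ref{lem:frame}. For the analysis, assume that $k=i(G)$
and fix an independent dominating set $I$ of size $k$.

By Proposition~\ref{prop:dom}, compute a dominating set $D$ of size $\Oh(k)$. For
each $v\notin D$ choose a neighbor $a(v)\in D$, and let $T_u=a^{-1}(u)$. For each
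$u\in D$, apply Proposition~\ref{prop:dom} to $G-u$ and $T_u$, obtaining a set $Z_u$.
For $v\notin D$ choose $b(v)\in Z_{a(v)}\cap N[v]$; note that $b(v)\ne a(v)$. Put
\[
g(x)=\sum_{v\in V(G)}x_v+\sum_{u\in D}|Z_u|(1-x_u)
     +\sum_{v\notin D}\bigl(1-x_{a(v)}-x_{b(v)}\bigr)_+ .
\]

\begin{claim}
$g(\one_I)\le Ck$ for a constant $C$ depending only on $t$.
\end{claim}
\begin{proof}
For $u\in D\setminus I$, the set $I\cap N[T_u]$ dominates $T_u$ in $G-u$, so
$|Z_u|=\Oh(|I\cap N[T_u]|)$. Contract $T_u\setminus I$ onto $u$, for all such $u$.
Since $I$ is independent, every vertex of $I\cap N[T_u]$ is now adjacent to $u$. The
resulting minor has $\Oh(k)$ edges within $D\cup I$, so the second sum is $\Oh(k)$.

Hence $X=I\cup D\cup\bigcup_{u\in D\setminus I}Z_u$ has size $\Oh(k)$. A vertex $v$
contributes to the third sum only if $a(v),b(v)\notin I$. Then either $v\in X$, or
$v$ has three distinct neighbors in $X$, namely $a(v)$, $b(v)$ and a vertex of $I$.
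So $v\in X^+$, and Lemma~\ref{lem:plus} applies.
\end{proof}

Let $K$ be the polytope of all $x\in[0,1]^{V(G)}$ such that $g(x)\le Ck$ and
$x_u+x_v\le1$ for every edge $uv$. It contains $\one_I$. Given $p\in K$ and
$\theta\in(0,1/2]$, define
\[
U=\{v: p_v>1-\theta\},\qquad Z=D\cup U\cup\bigcup_{u\in D\setminus U}Z_u .
\]
The set $U$ is independent, and $p_w<\theta$ for all $w\in N(U)$. A vertex
$v\notin Z\cup N[U]$ has $a(v)\notin U$, so $a(v)$ and $b(v)$ are two of its
neighbors in $Z$. Thus $(U,Z)$ is a frame. Moreover, $|Z|=\Oh(k/\theta)$ because
$g(p)\le Ck$.

We next bound the loss caused by $U$ by an affine function. Obtain $G'$ by
contracting every vertex of $N(U)\setminus Z$ onto a neighbor in $U$, and compute
$Z^+$ in $G'$. For $z\in Z$, let $\lambda_z(x)$ be $1-x_z$ if $z\in U$, be $x_z$ if
$z\in N(U)$, and be $0$ otherwise. Put
\[
L(x)=\sum_{z\in Z}\bigl(1+\deg_{G'[Z^+]}(z)\bigr)\lambda_z(x)
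    +\sum_{v\notin Z\cup N[U]}\bigl(\lambda_{a(v)}(x)+\lambda_{b(v)}(x)\bigr).
\]

\begin{claim}\label{cl:loss}
$|U|+i(G-N[U])\le k+L(\one_I)$.
\end{claim}
\begin{proof}
We have $|U|+|I\setminus N[U]|\le k+\sum_{z\in U}\lambda_z(\one_I)$. It remains to
count the vertices $v\notin N[U]$ that $I\setminus N[U]$ does not dominate. Such a
vertex has a neighbor $w\in I\cap N(U)$. Let $z\in Z$ be the image of $w$ in $G'$.
Either $z=w$, or $z$ is a neighbor of $w$ in $U$ and hence is not in $I$. In both
cases $\lambda_z(\one_I)=1$, and $vz$ is an edge of $G'$.

If $v\in Z^+$, this edge is counted in the degree of $z$. Otherwise $v$ has only two
neighbors in $Z$ in $G'$, so $z\in\{a(v),b(v)\}$ and $v$ is counted in the second
sum.
\end{proof}

\begin{claim}\label{cl:theta}
There is a constant $m=m(t,\eta)$ such that for every $p\in K$, some
$\theta\in[e^{-m}/2,1/2]$ gives $L(p)\le\eta k$.
\end{claim}
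\begin{proof}
Choose $\theta$ from this interval with density $1/(m\theta)$. We always have
$\lambda_z(p)\le\theta$, so by Lemma~\ref{lem:plus} the first sum in $L(p)$ is
$\Oh(\theta|Z|)$. Since $|D\cup U|=\Oh(k)$,
\[
\E[\theta|Z|]\le\Oh(k)\,\E\theta
 +\sum_{u\in D}|Z_u|\;\E\bigl[\theta\cdot\one(\theta\le1-p_u)\bigr]=\Oh(k/m).
\]
In the second sum write $a=a(v)$ and $b=b(v)$. Neither vertex is in $U$, so
$\lambda_a(p)$ is nonzero only if $0<p_a<\theta\le1-p_b$. The expected contribution
of this term is at most
\[
\frac{p_a}{m}\Bigl(\ln\frac{1-p_b}{p_a}\Bigr)_+\le\frac{(1-p_a-p_b)_+}{m},
\]
and the same holds for $\lambda_b(p)$. Hence $\E L(p)=\Oh(k/m)$.
\end{proof}

There are at most $|V(G)|+1$ possible sets $U$, so a suitable $\theta$ can be found in
polynomial time. Now run the algorithm of Proposition~\ref{prop:ellipsoid}, answering
a query $p$ as follows. If $p\notin K$, return a violated inequality of $K$. If
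$p\in K$, take $\theta$ from Claim~\ref{cl:theta}, add $(U,Z)$ to the list, and
return the inequality $L(x)\ge\lfloor\eta k\rfloor+1$. If $L$ is constant, stop
instead; in that case $L(\one_I)=L(p)\le\eta k$.

These answers are valid for the empty set, so the run takes polynomial time. They
cannot all be valid for $\{\one_I\}$, since otherwise the algorithm would not
distinguish the two cases. As $\one_I\in K$, some listed frame has
$L(\one_I)\le\eta k$. Claim~\ref{cl:loss} and the bound $|Z|=\Oh(e^mk)$ complete the
proof of Lemma~\ref{lem:frame}.

\subsection{Replacing classes by clauses}

We turn to Lemma~\ref{lem:formula}. Let $R=V(G_0)\setminus Z$. If a vertex of $R$ has
exactly two neighbors in $Z$, call this pair its \emph{type}. Take a maximal matching
$M$ among the edges whose ends have types and whose two types differ. Let $Y$ consist
of $Z$, the vertices of $R$ that have no type, and the ends of $M$. Applying
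Lemma~\ref{lem:plus} to $Z$ in the graph with $M$ contracted gives $|Y|=\Oh(|Z|)$.

Partition $R\setminus Y$ into \emph{classes} by type. There are $\Oh(|Z|)$ classes,
and no edge joins two of them. Let $e(C)$ be the number of edges between a class $C$
and $Y\setminus Z$. All such edges lie in $G[Y^+]$, so $\sum_C e(C)=\Oh(|Z|)$. Call
$C$ \emph{big} if $e(C)+2\le\eta|C|$, and let $V$ be $V(G_0)$ without the big
classes. Then $|V|=\Oh(|Z|/\eta)$.

Let $C$ be a big class. The graph $G[C]$ has maximum degree less than $t$, as
otherwise $G$ contains $K_{3,t}$. By Proposition~\ref{prop:sep}, we can find
$P_C\subseteq C$ with $|P_C|\le2\eta|C|$ such that $P_C$ contains all vertices of $C$
adjacent to $Y\setminus Z$, and $G[C\setminus P_C]$ has components of bounded size.
Compute a minimum independent dominating set $J_C$ of $G[C\setminus P_C]$ by brute
force.

The formula has variable set $V$ and the following clauses:
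\begin{itemize}
\item $\neg x_v$ with weight $1$, for every $v\in V$;
\item $\neg x_u\vee\neg x_v$ with weight $|V(G)|$, for every edge $uv$ of $G[V]$;
\item $x_a\vee x_b$ with weight $|J_C|+|P_C|$, for every big class $C$ of type
$\{a,b\}$.
\end{itemize}
In the last item we omit the literals of vertices outside $V$. If the clause becomes
empty, it adds a constant to the cost, which does not affect
Theorem~\ref{thm:watched}. The graph $H$ is $G[V]$ together with the edges $ab$ of
these clauses. It is a minor of $G$: contract one vertex of each big class into an
edge. We watch the vertices of degree at most $\eta^{-2}$ in $G[V]$. By
Proposition~\ref{prop:sparse}, only $\Oh(\eta^2|V|)=\Oh(\eta|Z|)$ vertices are not
watched. We say that a big class is \emph{violated} if its clause is violated.

For (a), let $I$ be a minimum independent dominating set of $G_0$, and let
$x=\one_{I\cap V}$. Suppose that $C$ is violated. Then $I\cap C$ dominates all but
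$e(C)$ vertices of $C$, so $|C|\le2t|I\cap C|$. Also, $I\cap(C\setminus P_C)$
dominates all but $t|P_C|$ vertices of $C\setminus P_C$, so
$|J_C|\le|I\cap C|+t|P_C|$.

An exposed vertex is dominated by $I\cap C$ for some big class $C$. This class is
violated, because $I$ is independent, and it has at most $e(C)+2\le\eta|C|$ neighbors
in $V$. Summing over the violated classes,
\[
\cost(x)\le|I\cap V|+\sum_{C}\bigl(|I\cap C|+\Oh(\eta)|C|\bigr)
        \le(1+\Oh(\eta))|I|.
\]

For (b), if $x$ violates the clause of an edge, then any maximal independent set of
$G_0$ will do. Otherwise, the support of $x$ together with the sets $J_C$ of the
violated classes is independent. Each vertex that it leaves undominated is watched
and exposed, or is an unwatched vertex of $V$, or lies in $P_C$ for a violated class
$C$. Extending the set greedily proves (b), and hence Lemma~\ref{lem:formula}.

\section{An approximation scheme for watched formulas}\label{sec:watched}

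In this section we prove Theorem~\ref{thm:watched}. We fix $h$ and $\Delta$. A clause
is \emph{local} if it has one variable or two variables adjacent in $H$, whether or
not it belongs to the formula. A unit clause $\ell$ is treated as $\ell\vee\ell$.

\subsection{Additional preliminaries on pseudo-distributions}

A \emph{pseudo-distribution} $\nu$ of level $R$ gives a probability distribution on
the assignments of each set of at most $R$ variables, and these distributions have
consistent marginals. For constant $R\ge\Delta+3$, linear programming finds one of
expected cost at most $\opt$ in polynomial time~\cite{SA}.

We can \emph{condition} on a variable, by sampling its value from $\nu$ and passing
to the conditional distributions. This lowers the level by one and preserves all
probabilities in expectation. We can also \emph{overwrite} variables by constants,
which preserves the level. The initial level will be large enough that at least
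$\Delta+3$ levels always remain. Define
\[
d(u,v)=\min\{\nu(x_u\ne x_v),\,\nu(x_u=x_v)\},\qquad
b(v)=\min\{\nu(x_v),\,\nu(\neg x_v)\}.
\]
Then $d$ satisfies the triangle inequality, and $|b(u)-b(v)|\le d(u,v)$. A vertex $u$
is \emph{constant} if $b(u)=0$; in this case $d(u,v)=b(v)$. For literals
$\ell,\ell'$ we have
\begin{equation}\label{eq:identity}
\nu(\ell\ne\ell')=2\nu(\ell\wedge\neg\ell')-\nu(\ell)+\nu(\ell').
\end{equation}

We start with a constant-factor rounding. It turns a padded partition into a
Lipschitz function, as in~\cite{Rao}.

\begin{lemma}\label{lem:coarse}
There is $C=C(h)$ such that, given $\nu$, one can sample in expected polynomial time
an assignment $A$ that violates each local clause $\kappa$ with probability at most
$C\nu(\neg\kappa)$. In particular, $A$ respects the constant vertices.
\end{lemma}
\begin{proof}
Apply Proposition~\ref{prop:padded} to $H$ with edge lengths $d$. Choose a center $c$
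in each part. For $v$ in this part, let $\ell_v$ be the literal of $v$ with
$\nu(\ell_v\ne x_c)\le1/4$. Let $r(v)$ be the minimum of $\gamma$ and the distance
from $v$ to the vertices outside its part. For a uniformly random sign $\xi$, put
$g(\ell_v)=\xi r(v)/2$ and $g(\neg\ell_v)=-g(\ell_v)$.

We claim that $|g(\ell)-g(\ell')|\le\nu(\ell\ne\ell')$ for literals of equal or
adjacent vertices $u,v$. In different parts, this holds because
$r(u),r(v)\le d(u,v)$. Within one part, for the pairs $(\ell_u,\ell_v)$ and
$(\neg\ell_u,\neg\ell_v)$ it follows from $|r(u)-r(v)|\le d(u,v)$. For the other two
pairs we have $\nu(\ell\ne\ell')\ge1/2\ge\gamma$.

Put $f(\ell)=\nu(\ell)-1/2+g(\ell)$. Then $f(\neg\ell)=-f(\ell)$, and
\eqref{eq:identity} gives $f(\neg\ell)-f(\ell')\le2\nu(\neg\kappa)$ for each local
clause $\kappa=\ell\vee\ell'$. Choose $\tau$ uniformly from $(0,\gamma/2)$, and make
true every literal with $f(\ell)>\tau$. Each variable receives a value with
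probability at least $1/4$. Call this trial \emph{bad} for $\kappa$ if it makes one
literal of $\kappa$ false without making the other true. This has probability at most
$8\nu(\neg\kappa)/\gamma$.

Repeat independent trials, and let each variable keep the first value that it
receives. The clause $\kappa$ can end up violated only if the first trial that
assigns one of its variables is bad. Summing a geometric series gives the bound with
$C=32/\gamma$.
\end{proof}

\subsection{Setting up the rounding}

\paragraph*{Regions.}
The algorithm gradually deletes vertices of $H$. A vertex is deleted only when it is
constant, and this constant is its final value. The components of the remaining graph
are called \emph{regions}. Every region $U$ carries its own pseudo-distribution on
all the variables, under which the vertices of $N(U)$ are constant and have their
final values. When a region splits, each new region receives a copy. Within $U$ we
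overwrite only variables of $U$. The \emph{current} probabilities for a vertex or an
edge are taken from the last region that contained the vertex or an end of the edge.

\paragraph*{Open vertices.}
Initially all watched vertices are \emph{open}. To \emph{close} $v$, we stop counting
its exposure and instead add a clause of weight $1$, either $x_v$ or $x_v\vee x_u$
for a rival $u$. This clause is violated whenever $v$ is exposed, so the cost of an
assignment can only grow. The requirement on clauses containing negated watched
variables is preserved.

Fix $\delta>0$. At the start and after every move, we close each open $v$ for which
one of these clauses has violation probability at most
$\nu(v\text{ is exposed})+\delta$. Consequently,
\begin{equation}\label{eq:open}
\nu(x_v=x_u=0)>\delta\quad\text{for every open $v$ and every rival $u$ of $v$.}
\end{equation}
Also, $v$ gets closed as soon as it and all its rivals are constant. Sometimes we
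close $v$ \emph{by force}, using the clause $x_v$; this costs at most $1$. A vertex is
\emph{settled} if it is constant and not open. Only settled vertices are deleted.

The \emph{length} of an edge $uv$ is $1$ if it has an open end, and $d(u,v)$
otherwise. The length of a subgraph is the sum of the lengths of its edges. A local
clause is \emph{tracked} if it belongs to the formula, or is a unit clause, or lies
on an edge with no open end.

\paragraph*{Moves.}
A random overwriting in $U$ has \emph{price} $\pi$ if:
\begin{enumerate}[(P1)]
\item for every tracked clause with a variable in $U$, the violation probability
grows in expectation by a factor of at most $1+\pi$;
\item for every $v\in U$, the expected probability that the new value of $x_v$
differs from the old one is at most $\pi$.
\end{enumerate}
We use three moves. To \emph{query} $S\subseteq U$, we condition on the vertices of
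$S$ and on the rivals of its open vertices. This settles $S$ and uses at most
$(\Delta+1)|S|$ levels. We give it price $0$.

To \emph{freeze} with parameter $\sigma\in(0,1/4]$, draw a threshold $\theta$ with
\[
\Pr[\theta>s]=F(s):=\min\{1,\ \sigma(1/s-2)\}\qquad(0<s\le1/2),
\]
and overwrite every $v\in U$ with $b(v)<\theta$ by its more likely value. We put
$F(0)=1$.

\begin{lemma}\label{lem:freeze}
A freeze has price $2\sigma$. We have $\theta\ge\sigma/(1+2\sigma)$ and
$\E\theta\ge\sigma(\ln\frac1{2\sigma}-1)$. After the freeze, every edge between an
unsettled vertex of $U$ and a settled or deleted vertex has length at least $\theta$.
\end{lemma}
\begin{proof}
The bounds on $\theta$ follow from the definition and from
$\E\theta\ge\int_\sigma^{1/2}F$. The last statement holds because an unsettled vertex
is open or has $b(v)\ge\theta$. Property (P2) follows from $sF(s)\le\sigma(1-2s)$.

For (P1), take a clause $\ell\vee\ell'$ with violation probability $a$. Let
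$p=\nu(\ell)\le p'=\nu(\ell')$ and $q=1-p'$, so that $a\ge q-p$. There are three
cases.

If $q\le p$, then $\ell'$ is never made false, and it is made true whenever $\ell$ is
made false. So the violation probability does not grow.

If $p<q\le1/2$, the new expected violation probability is
$a(1-F(p))+q(F(p)-F(q))$. The function $s(F(s)+2\sigma)=\min\{(1+2\sigma)s,\sigma\}$
is nondecreasing. Therefore
\[
q(F(p)-F(q))\le(q-p)(F(p)+2\sigma)\le a(F(p)+2\sigma),
\]
and the total is at most $(1+2\sigma)a$.

If $q>1/2$, the expected increase is at most
$pF(p)+p'F(p')\le2\sigma(1-p-p')\le2\sigma a$.
\end{proof}

The third move cuts a region along distance layers.

\begin{lemma}[Chop]\label{lem:chop}
For every $\pi>0$ there is $D=D(\pi,h,\delta)$ with the following property. Let $U$ be
a region and let $r\in N(U)$. For each $v\in U$, fix a shortest path $P_v$ from $v$ to
$r$ in $H[U\cup\{r\}]$. There is a move of price $\pi$ that deletes a random set
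$B\subseteq U$, closing its open vertices by force, such that:
\begin{enumerate}[(a)]
\item a connected subgraph of $H[U]$ of length $\lambda$ meets $B$ with probability at
most $\pi(\lambda+1)$;
\item for every new region $U'$ there is a connected set
$B'\subseteq(U\cup\{r\})\setminus U'$ such that, for all $v\in U'$, the first vertex
of $P_v$ outside $U'$ lies in $B'$, and the segment of $P_v$ before this vertex has
length at most $D$.
\end{enumerate}
All lengths here are measured before the move.
\end{lemma}
\begin{proof}
Let $f$ be the distance from $r$ in $H[U\cup\{r\}]$. Choose $s$ uniformly from
$(0,D)$, and let $B$ consist of all $v\in U$ with $f(v)\in[s+jD,\,s+jD+1]$ for some
integer $j\ge0$. The probability in (a) is at most $(\lambda+1)/D$.

Edges have length at most $1$. Hence, on a new region, $f$ takes values in $[0,s)$ or
in a single interval $(s+jD+1,\,s+(j+1)D)$. Property (b) holds with $B'=\{r\}$ in the
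first case, and with $B'=\{v:f(v)\le s+jD+1\}$ in the second.

It remains to make $B$ constant cheaply. Independently of $s$, sample $A$ by
Lemma~\ref{lem:coarse}, and let $\ell_v$ now denote the literal of $v$ that is true
under $A$. For $u,v\in U$, draw an arc $u\to v$ of weight
$\nu(\ell_u\wedge\neg\ell_v)$ whenever $\neg\ell_u\vee\ell_v$ is tracked. Choose
$\tau$ uniformly from $(0,1)$. Let $K$ be the set of vertices reachable from $B$ by a
directed path of weight at most $\tau$, and overwrite $K$ according to $A$.

We first show that $K$ lies within distance $\rho=5+12/\delta$ of $B$. Along a simple
directed path $v_0,\dots,v_m$ of weight less than $1$, identity \eqref{eq:identity}
gives
\[
\sum_{i=1}^m\nu(\ell_{v_{i-1}}\ne\ell_{v_i})\le3 .
\]
If an internal vertex $v$ is open, the clauses of its two arcs belong to the formula,
and one of them contains $\neg x_v$. This clause is $\neg x_v\vee\neg x_u$ for a rival
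$u$. By \eqref{eq:open}, its arc contributes more than $\delta$ to the sum. So there
are at most $6/\delta$ open internal vertices, and at most $12/\delta+2$ edges with an
open end. The other edges have total length at most $3$, which proves the bound
$\rho$.

A fixed vertex is within distance $\rho$ of $B$ with probability at most
$(2\rho+1)/D$, and this event depends only on $s$. This gives (P2).

For (P1), suppose that $A$ satisfies a tracked clause $\kappa$ and that the
overwriting increases its violation probability. Then $\kappa=\neg\ell_u\vee\ell_v$
with $u\in K$ and $v\notin K$. We must have $v\in U$, since otherwise $v$ is constant
and $\ell_v$ is surely true. So an arc of weight $\nu(\neg\kappa)$ leaves $K$. Given
$A$ and $s$, this has probability at most $\nu(\neg\kappa)$. Accounting also for the
event that $A$ violates $\kappa$, the expected increase is at most
\[
\frac{2(2\rho+1)}{D}\,(C+1)\,\nu(\neg\kappa).
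\]
It suffices to take $D$ large.
\end{proof}

\paragraph*{Schedules.}
A \emph{schedule} is a fixed finite list of steps. A step is a query to at most a
prescribed number of vertices, a freeze or a chop of prescribed price, or a deletion
of settled vertices. Each step is carried out, or skipped, in every current region.
The vertices involved may depend on the history. The price of a schedule is the sum
of the prices of its steps. The \emph{current cost} is the expected cost of the
current formula, evaluated with the current probabilities.

\begin{lemma}\label{lem:account}
Under a schedule of price $\pi$, the length of each edge grows in expectation by a
factor of at most $e^\pi$. If the current cost is $c$ and $w$ vertices are open, then
afterwards the expected current cost is at most
$e^\pi\bigl(c+(\delta+(\Delta+2)\pi)w\bigr)$.
\end{lemma}
\begin{proof}
On an edge with no open end, $d$ is the minimum of two sums of violation
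probabilities of tracked clauses. So (P1) and concavity bound its growth. Closing a
vertex does not increase any length.

For the cost, consider the current cost plus $\delta$ times the number of open
vertices. Ordinary closing does not increase this quantity, and conditioning
preserves it in expectation. A move of price $\pi'$ multiplies the contribution of
the clauses by at most $1+\pi'$. For each open vertex, it adds at most
$(\Delta+1)\pi'$ to the exposure probability by (P2), and at most $\pi'$ for closing
by force, by Lemma~\ref{lem:chop}(a).
\end{proof}

\subsection{Deleting most of a given set}

Consider a run of a schedule that starts in a region $U$. For a region $U'$ arising
in this run, let $X(U')$ be the set of vertices that the run has deleted from regions
containing $U'$, excluding those deleted by chops. A subgraph is \emph{touched} when
one of its vertices is deleted, in any way.

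\begin{lemma}\label{lem:targets}
For all $q\in\{0,\dots,h\}$, $\eps\in(0,1/2]$, $L\ge0$ and $M\ge1$, there are a
constant $R$ and a schedule of price at most $\eps$ with the following property.

Let $U$ be a region with a weighted family of connected subgraphs of $H[U]$, called
\emph{targets}, each of length at most $L$. Suppose that the targets are partitioned
into at most $M$ classes, and that each class has $q$ \emph{hubs}: pairwise disjoint
connected sets outside $U$, each adjacent to every target of the class. Then the
schedule can be run in $U$ so that:
\begin{enumerate}[(a)]
\item the expected weight of the untouched targets is at most $\eps$ times the total
weight;
\item $H[X(U')]$ has at most $R$ components, for every resulting region $U'$.
\end{enumerate}
The schedule and $R$ depend only on $q,\eps,L,M,h,\Delta$ and $\delta$.
\end{lemma}
\begin{proof}
We use downward induction on $q$. Normalize the total weight to $1$.

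\medskip\noindent\emph{The case $q=h$.}
No class contains $h$ pairwise disjoint targets, since together with its hubs they
would form a $K_{h,h}$ minor. From each class, sample $m=\lceil2h/\eps\rceil$ targets
independently according to weight. Among $m+1$ such samples, at most $h-1$ are
disjoint from all the others. By symmetry, the targets that meet no sample have
expected weight at most $(h-1)/(m+1)\le\eps/2$.

Let $\rho=\eps^2/8$. In each sample, choose a maximal set of vertices with pairwise
distances greater than $\rho$, measured within the sample. The sample is covered by a
closed walk of length at most $2L$, so this set has at most $2L/\rho+1$ vertices. Let
$S$ be the union of these sets. Query $S$, and freeze with $\sigma=\eps/2$. Then
delete those components of the subgraph induced by the settled vertices of $U$ that
meet $S$. Property (b) holds with $R=Mm(2L/\rho+1)$.

Suppose that a target meets a sample. Before the query, it is joined to $S$ by a path
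of length at most $\rho$. This path is either a single vertex of $S$, or has no open
vertex. By Lemma~\ref{lem:account} and Markov's inequality, its length after the
query is less than $\eps/4$ with probability at least $1-\eps/2$. In that event, all
its vertices have $b(v)<\eps/4\le\theta$, so the whole path is deleted. This proves
(a).

\medskip\noindent\emph{The case $q<h$.}
Query an arbitrary vertex $r\in U$ and delete it. In each new region, chop from $r$
with price $\eps/3$, and let $D$ be the constant of Lemma~\ref{lem:chop}.

For each target $Q$ avoiding $r$, fix a vertex $v\in Q$ before the chop. At any later
time, the \emph{leg} of $Q$ is the longest initial segment of $P_v$ with no deleted
vertex. It lies within the longest initial segment whose length before the chop was
at most $D$. This segment is fixed before the chop, and the total price will be at
most $\eps\le1/2$. So Lemma~\ref{lem:account} shows that, at all times, the expected
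length of the leg is at most $2D$, and that of $Q$ is at most $2L$.

Call $Q$ \emph{spoiled} if a later chop deletes a vertex of its current leg. Call it
\emph{live} if it is neither touched nor spoiled. Let $Q^+$ be the union of $Q$ and
its leg.

If $Q$ is live and lies in a region $U'$, then the vertex of $P_v$ that follows the
leg belongs either to the set $B'$ from the first chop, or to a component of
$H[X(U')]$. This connected set lies in $U\setminus U'$, so it is disjoint from the old
hubs. It therefore serves as a $(q+1)$-st hub for $Q^+$.

We now perform $T$ phases, where $T$ will be chosen below. Put
\[
\sigma=\frac{\eps}{6T},\qquad \eps'=\frac{\eps}{8T(2D+1)},\qquad
L'=\frac{16(L+D)}{\eps}.
\]
Each phase has three steps.
\begin{enumerate}
\item In every region, apply the induction hypothesis, with parameters $q+1$, $\eps'$
and $L'$, to those subgraphs $Q^+$ of live targets that have length at most $L'$.
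Their classes are given by the old class and the new hub.
\item Draw one threshold $\theta$, and use it to freeze all regions with parameter
$\sigma$.
\item In every region $U'$, delete all settled vertices that are joined to $X(U')$ by
a path of settled vertices of $U'$.
\end{enumerate}

Step 3 creates no new component of $H[X(U')]$. So if $R_i$ is the constant given by
the induction hypothesis in phase $i$, then in phase $j$ each region has at most
$M(2+R_1+\dots+R_{j-1})$ classes. We use this bound as the parameter $M$ in that
phase. Thus the schedule is fixed in advance, and (b) holds. Its price is at most
$\eps/3+2\sigma T+\eps'T\le\eps$. By Lemma~\ref{lem:chop}(a), the spoiled targets have
expected weight at most $\eps'T(2D+1)=\eps/8$.

It remains to show that few targets stay live. Let $y_Q$ be the weight of $Q$, and let
$\lambda_Q$ be the length of its leg. At the start of phase $j$, define
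\[
\omega_j=\E\sum_{Q\text{ live}}y_Q,\qquad
\Phi_j=\E\sum_{Q\text{ live}}y_Q(1+\lambda_Q).
\]

\begin{claim}\label{cl:potential}
$\Phi_{j+1}\le e^{\eps'+2\sigma}\,\Phi_j-(\omega_j-\eps/4)\,\E\theta$.
\end{claim}
\begin{proof}
Say that a live target $Q$ is \emph{hit} if $Q^+$ is touched during Step 1. By
Markov's inequality, the targets left out for being too long have expected weight at
most $\eps/8$. The induction hypothesis misses expected weight at most
$\eps'\le\eps/8$. So the hit targets have expected weight at least
$\omega_j-\eps/4$.

Let $Q$ be live at the start of the phase. Let $\lambda'_Q$ be the total length, at
the end of the phase, of the edges that formed its leg at the start. By
Lemma~\ref{lem:account}, the conditional expectation of $\lambda'_Q$ is at most
$e^{\eps'+2\sigma}\lambda_Q$. The new contribution of $Q$ to the potential is at most
$y_Q(1+\lambda'_Q)$.

If $Q$ is hit, its contribution is at most $y_Q(1+\lambda'_Q-\theta)$. This is clear
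if $Q$ is no longer live. Otherwise its leg has been shortened, and not by a chop. The
last vertex of the new leg is then adjacent, along the old leg, to a vertex of
$X(\cdot)$. It survived Step 3, so it is unsettled. By Lemma~\ref{lem:freeze}, the
edge between these two vertices has length at least $\theta$. This edge belongs to the
old leg but not to the new one.

Since $\theta$ is independent of Step 1, the claim follows.
\end{proof}

The numbers $\omega_j$ do not increase, and $\Phi_1\le1+2D$. If
$\omega_{T+1}>\eps/2$, then Claim~\ref{cl:potential} and Lemma~\ref{lem:freeze} give
\[
0\le\Phi_{T+1}\le2(1+2D)-\frac{\eps}{4}\,T\,\E\theta
 \le2(1+2D)-\frac{\eps^2}{24}\Bigl(\ln\frac{3T}{\eps}-1\Bigr).
\]
The constant $D$ does not depend on $T$, so we can choose $T$ to make the right-hand
side negative. Then $\omega_{T+1}\le\eps/2$. Every untouched target is live or
spoiled, and (a) follows.
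\end{proof}

Taking $q=0$ and single vertices as targets gives the form that we need.

\begin{corollary}\label{cor:localize}
For every $\eta\in(0,1/2]$ there is a schedule of price at most $\eta$ such that, for
any nonnegative weights on the undeleted vertices, it can be run so that the vertices
that remain undeleted have expected weight at most $\eta$ times the total.
\end{corollary}

\subsection{Finding an assignment}

Let $N$ be a large integer, and put $\eta=\delta=N^{-2}$. We start with a
pseudo-distribution of cost at most $\opt$, and apply Corollary~\ref{cor:localize} at
most $N+2$ times. The number of conditionings in these schedules is a constant, and it
determines the initial level.

\paragraph*{Removing the open vertices.}
Apply the corollary with weight $1$ on each watched vertex. Then close the remaining
open vertices by force. We now have an ordinary 2-CNF formula. By
Lemma~\ref{lem:account}, its expected current cost is at most
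\[
c:=e^{\eta}\bigl(\opt+(\Delta+3)\eta|W|\bigr)+\eta|W|.
\]
At all later times, the expected current cost is at most $\bar c:=e^{(N+1)\eta}c$.

\paragraph*{Removing the positive clauses.}
In each region, sample $A$ by Lemma~\ref{lem:coarse}. For every clause violated by $A$
with both variables in the region, put its weight on one of these variables. Apply the
corollary. Set aside those of these clauses that still have two undeleted variables.
Their expected weight is at most $C\eta c$, and we pay for them in full.

Rename the literals so that $A$ is zero on all undeleted vertices. Every clause with
two undeleted variables is now either an implication $\neg x_u\vee x_v$ or a
\emph{conflict} $\neg x_u\vee\neg x_v$.

For a region $U$, take the clauses with a variable in $U$, and substitute the values
of the deleted vertices. Let $c_U(x)$ be the weight of the clauses that $x$ violates,
and let $f_U(x)$ be the part that does not come from conflicts. The function $f_U$ is
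submodular. Let $m_U=\min f_U$. The next lemma is a form of roof duality; see~\cite{BH}.

\begin{lemma}\label{lem:flow}
In polynomial time one can compute a number $\lambda_U$, an assignment $x^*$ of $U$,
and a number $y_e\ge0$ for each conflict $e$, not exceeding its weight, such that:
\begin{enumerate}[(a)]
\item $\lambda_U$ is at most the expectation of $c_U$ under $\nu$;
\item $c_U(x^*)\le2\lambda_U-m_U$, and in particular $m_U\le\lambda_U$;
\item $\sum_e y_e\le\lambda_U$, and every assignment $x$ satisfies
$f_U(x)+\sum_{e\text{ violated by }x}y_e\ge\lambda_U$.
\end{enumerate}
\end{lemma}
\begin{proof}
Build a network on the literals of $U$, a source $\top$ and a sink $\bot=\neg\top$.
Here we write a unit clause as $\ell\vee\bot$. A clause $\ell\vee\ell'$ of weight $w$
gives arcs $\neg\ell\to\ell'$ and $\neg\ell'\to\ell$, each of capacity $w/2$. Take an
acyclic maximum flow. Let $\lambda_U$ be its value, and let $y_e$ be the total flow on
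the two arcs of $e$.

For (a), consider the cut $\{\ell:\nu(\ell)\ge\tau\}$ with $\tau$ uniform in $(0,1)$.
An arc $\ell\to\ell'$ leaves it with probability
$(\nu(\ell)-\nu(\ell'))_+\le\nu(\ell\wedge\neg\ell')$.

For (c), the arcs of conflicts go from positive to negative literals, and no arc goes
from a negative to a positive literal. So each flow path uses at most one arc of a
conflict, and $\sum_e y_e\le\lambda_U$. The literals true under $x$, together with
$\top$, form a cut. The arcs leaving it are those of the violated clauses, which gives
the second inequality.

For (b), let $S$ be the source side of a minimum cut. Set $x'_v=1$ if and only if
$x_v\in S$, and set $x''_v=1$ if and only if $\neg x_v\notin S$. The clauses other than
conflicts contribute $(f_U(x')+f_U(x''))/2$ to the cut. A conflict on $uv$ of weight
$w$ contributes $(w/2)(x'_ux''_v+x'_vx''_u)$, which equals $w$ if
$x^*:=x'\wedge x''$ violates it. By submodularity,
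$f_U(x^*)\le f_U(x')+f_U(x'')-m_U$. Adding up gives (b).
\end{proof}

\paragraph*{Closing the gap.}
In one \emph{round}, we apply Lemma~\ref{lem:flow} in every region, put the weight
$y_e$ on one end of each conflict $e$, and apply Corollary~\ref{cor:localize}. After
$j$ rounds, let $\Gamma_j$ be the weight of the violated clauses whose variables are
all deleted, not counting the clauses set aside. Put
\[
M_j=\Gamma_j+\sum_U m_U,\qquad \Lambda_j=\Gamma_j+\sum_U\lambda_U .
\]
By Lemma~\ref{lem:flow}, we have $0\le M_j\le\Lambda_j$ and $\E\Lambda_j\le\bar c$.

\begin{claim}\label{cl:round}
$\E M_{j+1}\ge(1-\eta)\,\E\Lambda_j$.
\end{claim}
\begin{proof}
Let $U$ be a region before the round. Define $x$ on $U$ by the values of the newly
deleted vertices and by minimizers of $f_{U'}$ in the new regions $U'$. The clauses of
$U$ contribute to $M_{j+1}$ the weight of all those that $x$ violates, except for
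conflicts with both ends undeleted. By Lemma~\ref{lem:flow}(c), this is at least
$\lambda_U$ minus the sum of $y_e$ over the conflicts with both ends undeleted. That
sum has expectation at most $\eta\sum_ey_e\le\eta\lambda_U$.
\end{proof}

Choose $J$ uniformly from $\{0,\dots,N-1\}$. Perform $J$ rounds, and then complete the
assignment by $x^*$ in every region. By Claim~\ref{cl:round},
$\E[\Lambda_j-M_j]\le\E M_{j+1}-\E M_j+\eta\bar c$. Averaging over $j$ gives
\[
\E[\Lambda_J-M_J]\le\bar c/N+\eta\bar c .
\]
By Lemma~\ref{lem:flow}(b), the expected cost of the output is at most
\[
C\eta c+\E[2\Lambda_J-M_J]\le C\eta c+(1+1/N+\eta)\,\bar c .
\]
For $N$ large enough in terms of $h$, $\Delta$ and $\eps$, this is at most
$(1+\eps)\opt+\eps|W|$.

Finally, the algorithm makes a constant number of steps. Each step handles at most
$|V(H)|$ regions, whose pseudo-distributions have polynomial size. For each random
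real number, only its position among polynomially many rational numbers matters, so it
can be sampled in expected polynomial time. This completes the proof of
Theorem~\ref{thm:watched}.

\section{Hardness on $K_5$-minor-free and $K_{4,4}$-minor-free graphs}\label{sec:hard}

\begin{proof}[Proof of Theorem~\ref{thm:hard}]
We reduce from planar monotone 3-SAT, which is NP-complete~\cite{dBK}. An instance
comes with a planar drawing in which the variables lie on a line. Each clause has at
most three literals, and it is either all positive and drawn above the line, or all
negative and drawn below it. Replacing each variable by an edge between its two
literals gives a planar graph on the literals and clauses. Let $s$ be its number of
vertices. Obtain $G$ by replacing each clause vertex with
$N=s^{\lceil3/\eps\rceil}$ pairwise nonadjacent copies.

If the formula is satisfiable, the true literals form an independent dominating set,
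so $i(G)\le s$. Suppose that it is not satisfiable. The literals in an independent set
are consistent, so they miss some clause. An independent dominating set must then
contain all copies of that clause, and so $i(G)\ge N$. Since $n\le sN$, we have
$N/s>n^{1-\eps}$.

Deleting each clause vertex of the planar graph and turning its neighborhood into a
clique preserves planarity. Hence $G$ is a subgraph of a graph obtained from a planar
graph by clique-sums of order at most three with complete graphs on at most four
vertices. Every $4$-connected minor of such a graph is a minor of a summand, and is
therefore planar. Both $K_5$ and $K_{4,4}$ are $4$-connected and nonplanar.
\end{proof}

\section{Conclusions and Further Research}\label{sec:concl}

Theorems~\ref{thm:main} and~\ref{thm:hard} determine the approximability of \IDS\
whenever the excluded minor is a complete bipartite graph $K_{s,t}$ with $s\le t$.
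There is a randomized approximation scheme for $s\le3$, and approximation within
$n^{1-\eps}$ is NP-hard for $s\ge4$. The two halves of the algorithm use sparsity in
different ways. The rounding works for any excluded minor. The exclusion of $K_{3,t}$
is needed only in the reduction, where it ensures that all heavy constraints are
binary.

Our scheme is not practical. The exponent of its running time is governed by the level
of the hierarchy, which grows extremely fast with $1/\eps$ because of the nested
induction in Lemma~\ref{lem:targets}. We leave open whether planar graphs admit a
scheme with running time $f(\eps)\,n^{\Oh(1)}$, and we have not attempted to
derandomize the algorithm.

It also remains to classify all minor-closed classes. Excluding some $K_{3,t}$ is not
necessary for approximability, as graphs of bounded treewidth show. Is it true that on
every minor-closed class, \IDS\ either has an approximation scheme or is NP-hard to
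approximate within $n^{c}$ for some $c>0$?

\end{document}
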